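# Nodal sets beyond the analytic category: unbounded exponents and the necessity of analyticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the exponent in Logunov's polynomial bound for nodal volume must grow at least logarithmically with the dimension. For Gevrey metrics of order $s$, Hezari's exponent $s/2$ is the best dimension-free exponent. Yau's upper bound fails by a power of the eigenvalue for every $s>1$ in every dimension $n\ge3$. For $n\ge5$ it fails in every Denjoy–Carleman class other than the analytic class, including the quasianalytic ones.

## 1. Introduction

Let $(M,g)$ be a closed Riemannian $n$-manifold, let $-\Delta_gU=\lambda U$, and put $\mathcal N(U)=\mathcal H^{n-1}(\{U=0\})$. Yau [Y] conjectured that $\mathcal N(U)\asymp\sqrt\lambda$. Logunov [Lo2] proved the lower bound for smooth metrics. The upper bound depends on the regularity of $g$.

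A *weight sequence* $(\mathcal M_j)$ is nondecreasing and log-convex, with $\mathcal M_0=1$. The Denjoy–Carleman class $C^{\mathcal M}$ is defined by $|\partial^jh|\le C^{j+1}j!\,\mathcal M_j$, where $\partial^j$ is any partial derivative of order $j$. The function $\omega(t)=\mathcal M_{\lceil t\rceil}^{1/\lceil t\rceil}$ is nondecreasing. Bounded $\omega$ gives the analytic class, and $\mathcal M_j=j!^{s-1}$ gives the Gevrey class $G^s$.

The best previous results are as follows.

- $\mathcal N\le C\sqrt\lambda$ for analytic metrics (Donnelly–Fefferman [DF]) and for smooth surfaces (OpenAI [O1]).
- $\mathcal N\le C\lambda^{\alpha(n)}$ for smooth metrics (Logunov [Lo1]).
- $\mathcal N\le C\lambda^{s/2}$ for $G^s$ metrics (Hezari [He]). Li [Li] lowered $s$ to a dimension-dependent $p_s\in(1,s)$. For weights of moderate growth, Li also proved $\mathcal N\le C\sqrt\lambda\,\omega(\sqrt\lambda)^{\theta}$ with $\theta=\theta(n)<1$.
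- There are smooth metrics with $\mathcal N/\sqrt\lambda$ unbounded for $n\ge3$ (OpenAI [O2]). For $n\ge5$ there are smooth metrics with $\mathcal N\ge\lambda^{1/2+\epsilon_0}$ along a sequence, for one fixed $\epsilon_0>0$ (OpenAI [O3]).

These results leave open whether one exponent works in all dimensions, and whether Yau's bound survives in some class larger than the analytic one. We answer both questions.

**Theorem 1.** There are numbers $0<\beta_n<1$ and $\gamma_n>0$, for $n\ge3$, and an absolute constant $C$ such that
$$\beta_n\le \frac C{\log n},\qquad \gamma_n\ge1-\frac C{\log n},$$
and the following holds. If $s>1$ and
$$2\alpha<1+\frac{\gamma_n(s-1)}{1+\beta_n(s-1)},$$
then some conformally flat $G^s$ metric on $\mathbb T^n$ has real eigenfunctions $U_j$ with $\lambda_j\to\infty$ and $\mathcal N(U_j)\ge\lambda_j^{\alpha}$.

Letting $s\to\infty$ or $n\to\infty$ gives the first two of the following consequences.

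**Corollary.**

1. Any exponent valid in Logunov's theorem satisfies $\alpha(n)\ge c\log n$. In particular, for every $\alpha$ some smooth closed manifold has infinitely many eigenfunctions with $\mathcal N\ge\lambda^\alpha$.
2. For each $s>1$, the smallest exponent valid for $G^s$ metrics in all dimensions is exactly $s/2$.
3. Yau's bound fails by a power of $\lambda$ in every $G^s$, $s>1$, already in dimension three.

**Theorem 2.** Let $n\ge5$ and let $\omega$ be unbounded. Some $C^{\mathcal M}$ metric on $\mathbb T^n$ has real eigenfunctions with $\lambda_j\to\infty$ and $\mathcal N(U_j)/\sqrt{\lambda_j}\to\infty$. If moreover $\omega(t)=t^{o(1)}$ and $\gamma<\gamma_n$, one can arrange
$$\mathcal N(U_j)\ge\sqrt{\lambda_j}\;\omega(\sqrt{\lambda_j})^{\gamma}.$$

Thus for $n\ge5$, *Yau's upper bound holds throughout $C^{\mathcal M}$ if and only if $C^{\mathcal M}$ is the analytic class*. Li's bound has the correct form, and its exponent $\theta(n)$ must tend to $1$. All our metrics can be taken arbitrarily $C^\infty$-close to the flat one. We do not determine the optimal exponent in any fixed dimension, and we do not settle the quasianalytic case for $n=3,4$.

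**Method.** The outline comes from [O2, O3]. One builds an envelope $e^{k\varphi}$ with $\int|\nabla\varphi|$ large, sums random wave packets beneath it, corrects the metric, and iterates using simple eigenvalues. Section 3.1 combines the two corrugations of [O2] with the repeatable gain of [O3]. The packets are complex WKB states, as in [DSZ, HS].

There are three main new ingredients.

- A high-dimensional envelope based on concentration of measure (Section 3.2).
- A correction by exponentially small trigonometric polynomials, obtained by duality (Section 5).
- A magnetic well, which replaces the unperturbed region that quasianalyticity forbids.

## 2. Setting

Let $\mathbb T^d=\mathbb R^d/(2\pi\mathbb Z)^d$, with fundamental cube $[-\pi,\pi]^d$. For $f>0$ on $\mathbb T^d$, put $\rho=f^{4/(n-2)}$. We treat two cases together.

- **Case I** (Theorem 1). Here $n=d\ge3$, $M=\mathbb T^d$ and $g=\rho\,dx^2$. Put $y=x_1$, $A=0$, $\iota=0$.
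- **Case II** (Theorem 2). Here $d\ge4$ is even, $n=d+1$, $M=\mathbb T^d\times\mathbb T$ and $g=\rho\,(dx^2+(dt+A(x)\cdot dx)^2)$. Put $y=x$, $\iota=1$.

For $k\in\mathbb N$ let
$$P=\nabla_A^2+V,\qquad \nabla_A=\nabla-ikA,\qquad V=\lambda\rho-\iota k^2-\Delta f/f .$$
If $Pu=0$, then $U=f^{-1}\operatorname{Re}(e^{i\iota kt}u)$ satisfies $-\Delta_gU=\lambda U$. We shall have $\lambda=k^2+O(k)$, so $V=k^2q+O(k)$ with $q=\rho-\iota$.

Let $P'(b,a)$ be the derivative of $P$ with respect to $(f,A)$ in the real direction $(b,a)$. Integration by parts gives
$$\operatorname{Re}\int\bar v\,P'(b,a)u=\int b\,\mathcal D\Big(\frac{\operatorname{Re}\bar uv}{f}\Big)+k\int a\cdot\operatorname{Im}(\bar v\nabla_Au+\bar u\nabla_Av).\tag{1}$$
Here $\mathcal D=-\Delta+\frac4{n-2}\lambda\rho+\Delta f/f$, whose potential is at least $ck^2$ for large $k$.

For a real function $\varphi$ write $p=\nabla\varphi$, $\nu=p/|p|$ and $H=D^2\varphi$. With $B_{ij}=\partial_iA_j-\partial_jA_i$, define the bracket
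$$\mathfrak B[\varphi]=\max\Big\{H(p,p)+H(\xi,\xi)+\tfrac12p\cdot\nabla q+B(p,\xi):\ \xi\perp p,\ |\xi|^2=|p|^2+q\Big\}.$$
Changing the sign of $\xi$ always makes $B(p,\xi)\ge0$.

**The model.** Let $\mathcal J$ be the standard complex structure. Put
$$\rho_0=1-2\kappa_0\sum_i(1-\cos y_i),\quad A_0=b_0\mathcal J(\sin x_1,\dots,\sin x_d),\quad \varphi_0=\delta_0(e^{-|y|^2}-1),$$
and let $f_0$ correspond to $\rho_0$. In Case I take $A_0=0$, $b_0=0$, $\kappa_0>0$ small and $\delta_0=\sqrt{\kappa_0}/4$. In Case II take $b_0>0$ small, $\delta_0=b_0/10$, and then $\kappa_0>0$ sufficiently small.

The class $G^{1+}=\bigcap_{\sigma>1}G^\sigma$ contains cutoff functions. Define a space $\mathcal V$ of real perturbations.

- In Case I, $\mathcal V$ consists of the pairs $(b,0)$ with $b\in G^{1+}$ vanishing near $\{y=0\}$.
- In Case II, $\mathcal V$ consists of the pairs $(\vartheta b,\vartheta a)$, where $b,a$ are trigonometric polynomials and $\vartheta=(\sum_i(1-\cos x_i))^2$.

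Let $\mathcal U$ be the set of $(f,A)\in(f_0,A_0)+\mathcal V$ lying in a small open $C^2$ ball about the model.

**Lemma 3.** If the ball is small enough, every $(f,A)\in\mathcal U$ satisfies $q\ge-|\nabla\varphi_0|^2/100$ and $\mathfrak B[\varphi_0]>0$ on $[-\pi,\pi]^d\setminus\{y=0\}$.

*Proof.* In Case I, $q>0$, and for the model
$$\mathfrak B[\varphi_0]=8\delta_0^3y^2(2y^2-1)e^{-3y^2}+2\kappa_0\delta_0\,y\sin y\,e^{-y^2}\ge cy^2 .$$
A perturbation in $\mathcal V$ of $C^2$ norm $\epsilon$ changes this by $O(\epsilon y^2)$.

In Case II, $|q|\le2\kappa_0|x|^2$ and $|\nabla q|\le4\kappa_0|x|$, while $|p|\asymp|x|$. As $\kappa_0\to0$ we get $q=o(|p|^2)$ and
$$\mathfrak B[\varphi_0]/|p|^2=4\delta_0(|x|^2-1)e^{-|x|^2}+|B\nu|+o(1).$$
For $|x|\le1.1$ we have $|B\nu|\ge b_0/2>4\delta_0$. For $|x|\ge1.1$ the first term is positive. ∎

Through Section 5 we fix $(f,A)\in\mathcal U$. Unless stated otherwise, constants may depend on this pair. They never depend on the large parameters $k$ and $R$.

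## 3. Envelopes

In this section, norms of derivatives are Euclidean operator norms.

**Proposition 4.** There are $0<\beta<1$ and $\gamma>0$, depending only on $d$, with $\beta\le C/\log d$ and $\gamma\ge1-C/\log d$ for an absolute $C$, such that the following holds.

Fix a small ball $\mathcal O\Subset(-\pi,\pi)^d\setminus\{y=0\}$. For each $R\ge2$ there are a smooth $\varphi$, equal to $\varphi_0$ outside $\mathcal O$, and radii $0<r(x)\le1$ with
$$\int_{\mathcal O}|\nabla\varphi|\ge cR^\gamma.\tag{2}$$
For each fixed $y_0>0$, at all points of the cube with $|y|\ge y_0$,
$$c\le|p|\le CR^{1-\beta},\qquad |p|r\ge cR^{-\beta},\qquad q\ge-|p|^2/3,\tag{3}$$
$$\mathfrak B[\varphi]\ge c|p|^3/r,\qquad \sup_{B(x,r)}|D^j\varphi|\le C|p|r^{1-j}\quad(j=2,3).\tag{4}$$

It suffices to prove this for each $m\in\mathbb N$ with $R^{1-\beta},R^{-\beta},R^\gamma$ replaced by $G^m,\varepsilon^m,\Gamma^m$, where $G,\Gamma>1>\varepsilon$ depend only on $d$. One then takes $(G/\varepsilon)^m\asymp R$, which gives
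$$\beta=\frac{\log(1/\varepsilon)}{\log(G/\varepsilon)},\qquad\gamma=\frac{\log\Gamma}{\log(G/\varepsilon)}.\tag{5}$$
Section 3.1 does this for every $d\ge3$. Section 3.2 gives the asserted bounds for large $d$. For the remaining $d$ they follow by enlarging $C$.

**Seeds.** Suppose $\mathfrak B[\varphi](x_0)>0$ and $p_0=\nabla\varphi(x_0)\neq0$. For any large $T$ we can make $\varphi$ equal to
$$\varphi_T=\varphi(x_0)+p_0\cdot(x-x_0)+\tfrac T2|x-x_0|^2$$
near $x_0$, by a $C^1$-small local change that preserves $\mathfrak B>0$.

To do so, take $\varphi+\chi(\varphi_T-\varphi)$, where $\chi$ is a logarithmic cutoff with shrinking support and $|x-x_0||\nabla\chi|+|x-x_0|^2|D^2\chi|=o(1)$. On that support the Hessian is $(1-\chi)H(x_0)+\chi T\,\mathrm{Id}+o(1)\ge H(x_0)-o(1)$.

### 3.1. Every dimension $d\ge3$

Write $t_-=\max(-t,0)$ and
$$\mathfrak m=\max_{e\perp p,\,|e|=1}\big[H(e,e)-\tfrac32H(\nu,\nu)_-\big].$$
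If $q\ge-|p|^2/3$ and $\mathfrak m\ge0$, then
$$\mathfrak B\ge\tfrac23|p|^2\mathfrak m-\tfrac12|p||\nabla q|.\tag{6}$$
Call a cube of side $r$ an *$(a,r,C')$-cell* if on it
$$|\nabla\varphi|\ge a,\qquad |D^j\varphi|\le C'ar^{1-j}\ \ (j=1,2,3),\qquad \mathfrak m\ge a/(C'r).$$

**Lemma 5.** There are $C_0,\Gamma>1$ depending only on $d$, and for each $C'\ge1$ numbers $r_*<1<C_1$ depending only on $d,C'$, with the following property. In the interior of any $(a,r,C')$-cell $Q$, one can modify $\varphi$ to $\tilde\varphi$ so that on $Q$
$$|\nabla\tilde\varphi|\ge a/2,\qquad|D^j\tilde\varphi|\le C_1ar^{1-j}\ \ (j=1,2,3),\qquad\mathfrak m\ge a/(2C'r).$$
Moreover, $Q$ contains nonoverlapping $(a',r_*r,C_0)$-cells $Q'$ for $\tilde\varphi$, with $a\le a'=a'(Q')\le C_1a$ and at distance at least $r_*r$ from $\partial Q$, such that
$$\sum_{Q'}\int_{Q'}|\nabla\tilde\varphi|\ge\Gamma\int_Q|\nabla\varphi|.$$

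*Proof.* Choose a smooth increasing $Y$ on $[0,1]$ with $Y(t)>t$ on $(0,1)$. Require that $Y=t+t^3$ near $0$, that $Y=t+e^{-2/(1-t)}$ near $1$, and that $Y$ is close to $1$ outside a small neighbourhood of $0$. Define $w$ by $w'=\sqrt{Y/t-1}$, with $w=0$ for $t\ge1$. Then $w(|z|)$ is smooth on $\mathbb R^2$, and
$$tw'(w'')_-\le\tfrac12(1+w'^2),\qquad|w''|\le C(w'/t)^{1/2}.\tag{7}$$
Also
$$\Gamma_0:=\frac14\int_{|z|<1}\sqrt{1+w'^2}\,dz=\frac\pi2\int_0^1\sqrt{tY}\,dt>1,$$
because this number is close to $\pi/3$. Normalize $a=r=1$, and fix a small $\delta$ depending only on $d$ and $w$.

*Step 1.* Divide $Q$ into cubes of small side $s_1$. At the centre of one, let $e$ attain $\mathfrak m$, and choose a unit vector $e'\perp e,\nu$. For a large $L=L(C')$, every unit $v\in\operatorname{span}(e,e')$ satisfies
$$H(v,v)+L(v\cdot e')^2-\tfrac32H(\nu,\nu)_-\ge3/(4C').$$
Add $s_2^2\chi h(e'\cdot x/s_2)$. Here $h$ is $1$-periodic with $h''=L$ on $[0,1-\delta]$, and the cutoff $\chi$ equals $1$ on a proportion $1-\delta$ of the cube.

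As $s_2\to0$, the gradient changes by $o(1)$ and the Hessian by $\chi h''e'\otimes e'+o(1)$. Fix $s_1$, and then $s_2$, small enough. Then $\mathfrak m\ge2/(3C')$ everywhere. On a union of slabs filling a proportion $1-3\delta$ of each cube, there is moreover at each point a *two-plane* orthogonal to $\nu$ whose unit vectors all satisfy
$$H(v,v)-\tfrac32H(\nu,\nu)_-\ge2/(3C').$$

*Step 2.* Let $\epsilon\to0$, and fill almost all of these slabs with cubes of side $\epsilon^{1/3}$. At the centre of one, write the gradient as $b\nu_0$ with $|\nu_0|=1$, and let $z$ be orthonormal coordinates on the two-plane. Add $b\epsilon\chi F(z/\epsilon)$, where $F$ is the $(2\mathbb Z)^2$-periodization of $w(|z|)$. The cutoff $\chi$ again equals $1$ on a proportion $1-\delta$ of the cube, and $|\nabla\chi|\le C\epsilon^{-1/3}\chi^{1/2}$.

In one of the discs, let $t\in[0,1]$ be the rescaled radius, and let $\mathbf n,\tau$ be the radial and angular unit vectors. Put $g=\chi w'(t)$ and $\kappa=g/(\epsilon t)$. The new gradient is $b(\nu_0+g\mathbf n)+O(\epsilon^{1/3})$. The added Hessian is $b$ times
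$$\kappa\,\tau\otimes\tau+\epsilon^{-1}\chi w''\,\mathbf n\otimes\mathbf n+w'(\nabla\chi\otimes\mathbf n+\mathbf n\otimes\nabla\chi)+O(\epsilon^{1/3}).\tag{8}$$
Let $\tilde\nu$ be the new gradient direction. Choose a unit vector $e=\tau+O(\epsilon^{1/3})$ orthogonal to $\mathbf n$ and $\tilde\nu$. The value of (8) on $(e,e)$ is at least $\kappa-o(1+\kappa)$.

On $(\tilde\nu,\tilde\nu)$ we use $\tilde\nu\cdot\mathbf n=g(1+g^2)^{-1/2}+O(\epsilon^{1/3})$. By (7),
$$\epsilon^{-1}\chi(w'')_-\frac{g^2}{1+g^2}\le\frac\kappa2 .$$
Since $g\le\epsilon\kappa$ and $\chi|w''|\le C\sqrt{\epsilon\kappa}$, the other possibly negative terms total at most
$$C\chi|w''|\big(\epsilon^{-2/3}g+\epsilon^{-1/3}\big)+C\epsilon^{-1/3}g^{1/2}(g+\epsilon^{1/3})+C\epsilon^{1/3}=o(1+\kappa).$$
The old Hessian contributes at least $2/(3C')-O(g+\epsilon^{1/3})$. Hence
$$\mathfrak m\ge2/(3C')+b\kappa/4-o(1+\kappa).$$

*Step 3.* On $\{\chi=1,\ \delta\le t\le1-\delta\}$, for small $\epsilon$,
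$$|\nabla\tilde\varphi|\ge\max(1,b),\qquad |D^j\tilde\varphi|\le Cb\epsilon^{1-j},\qquad\mathfrak m\ge cb/\epsilon .$$
Here $c,C$ depend only on $d,w,\delta$, because the old second and third derivatives stay bounded as $\epsilon\to0$. Take as $Q'$ the grid cubes of side $r_*=\delta\epsilon$ contained in this set. They carry a gradient integral of at least $(1-O(\delta))\Gamma_0\int_Q|\nabla\varphi|$, with implied constant independent of $C'$. ∎

Now plant a seed in $\mathcal O$. A small cube in it is an $(a,r,C')$-cell with $a$ close to $|p_0|$ and $C'=a/(Tr)\ge C_0$. Apply Lemma 5 to it, and then $m$ more times to all resulting cells, with $C'=C_0$.

Throughout the initial cube, $\mathfrak m\ge T/2$ and $|p|\ge|p_0|/3$. For large $T$, Lemma 3 and (6) give $q\ge-|p|^2/3$ and $\mathfrak B\ge|p|^2\mathfrak m/2$.

If the deepest cell containing $x$ has generation $j$, let $r(x)$ be a small fixed multiple of its side. Then $B(x,r(x))$ meets no cell of generation $j+2$, and for $j\geq1$ it lies in the parent cell. This gives (4). Outside the initial cube, take $r$ constant. We obtain (2) and (3) with $G=C_1$, $\varepsilon=r_*$ and the $\Gamma$ of Lemma 5, all for $C'=C_0$.

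### 3.2. High dimensions

In high dimensions, a codimension-two surface of bounded curvature can pass within distance $1/L$ of a fixed proportion of all points. A logarithmic well along it multiplies typical slopes by about $L$, and it shrinks the length scale only by the same factor $L$.

In this subsection $c$, $C$ and implied constants are *absolute* unless they carry a subscript. Let $L$ be the largest integer with $2L^3\le d-1$. We choose small absolute constants $t_*$ and then $\varepsilon<1/4$, and finally assume that $L$ is large.

Finitely many steps of Section 3.1 produce a point where $|p_0|$ is as large as we wish. Plant a seed there. After rescaling $x$ and $\varphi$, it is $p_*\cdot x+|x|^2/2$ on $|x|\le10$, with $|p_*|$ as large as we wish. Choose orthogonal subspaces $X_0,\dots,X_{L-1}\subset p_*^\perp$, each a copy of $\mathbb R^{L^2}\times\mathbb R^{L^2}$. Their indices are read modulo $L$.

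**Construction.** On $\mathbb R^{L^2}$ put
$$\mathsf s=L^{-2}\sum_i\cos Lx_i,\qquad\mathsf v=|\nabla\mathsf s|^2=L^{-2}\sum_i\sin^2Lx_i,\qquad Z=\mathsf s\,\varpi(\mathsf v),$$
where $\varpi$ is a fixed smooth function equal to $\mathsf v^{-1/2}$ for $\mathsf v\ge1/8$. These three functions have absolute $C^2$ bounds. Where $\mathsf v\ge1/8$, we have $\nabla Z=\nabla\mathsf s/|\nabla\mathsf s|+O(|Z|)$.

For $j\ge0$, let $x',x''$ be the two components of $L^jx$ in $X_j$. Define
$$z_j=(Z(x'),Z(x'')),\qquad D_j=100\sum_{x^*\in\{x',x''\}}\Big[(L\mathsf s(x^*)-1)^2+(\mathsf v(x^*)-\tfrac12)^2\Big]-1,$$
and $D_{-1}=|x|^2-25$. Fix a smooth $\chi:\mathbb R\to[0,1]$, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Put
$$\zeta_j=\chi(2-8\mathsf v(x'))+\chi(2-8\mathsf v(x''))+\sum_{i=-1}^{j-1}\chi(2^{j-i}D_i),\qquad t_j=\big(|z_j|^2+L^{-2}+\zeta_j^4\big)^{1/2}.$$
Fix a smooth $W$ on $(0,\infty)$ with $W=0$ on $[1,\infty)$ and $W'(t)=(1+t^{1/4})/t$ for $t\le\frac12$. The envelope is
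$$\varphi=p_*\cdot x+\tfrac12|x|^2+\sum_{j=0}^m\psi_j,\qquad\psi_j=\varepsilon^{j+1}W(t_j).$$

Let $\Omega_j=\{t_j<1\}$ for $j\le m$, and $\Omega_{m+1}=\emptyset$. On $\Omega_j$ both level-$j$ values of $\mathsf v$ exceed $1/8$, and $D_i<2^{i-j}$ for $i<j$. Consequently
$$|x|<6,\qquad\zeta_i=0,\qquad1\le L|z_i|\le3\qquad\text{on }\Omega_j\quad(0\le i<j).\tag{9}$$
In particular the $\Omega_j$ decrease, and on $\Omega_j$ each earlier $\psi_i$ depends only on the $X_i$ variables.

Where $D_i\le1$, we have $|D^lD_i|\le CL^{l(i+1)}$ for $l=1,2$. Summing a geometric series gives $|D^l\zeta_j|\le CL^{lj}$. Also $|D^l\psi_j|\le C_d\,\varepsilon^jL^{lj}$ for $l\le3$.

We now work at a point of $\Omega_j\setminus\Omega_{j+1}$.

**The Hessian.** We claim that
$$\lambda_{\max}(H)+\lambda_{\min}(H)\ge c\,\varepsilon^jL^{2j}.\tag{10}$$
Let $e',e''\in X_j$ be the unit directions of $\nabla\mathsf s$ in the two factors, and let $\Pi$ project onto their span. Put $t=t_j$ and $\mathbf n=(Z(x')e'+Z(x'')e'')/t$, so that $|\mathbf n|\le1$. Since $\zeta_j^2\le t$, differentiating in the variable $L^jx$ gives
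$$D^2(t^2/2)=\Pi+O(t),\qquad\nabla t=\mathbf n+O(t^{1/2}).$$
For $t\le\frac12$, put $b=-tW''/W'\in[0,1-t^{1/4}/8]$. Then
$$D^2\psi_j=\varepsilon^{j+1}L^{2j}\,\frac{W'(t)}t\big[G_j+O(t^{1/2})\big],\qquad G_j=\Pi-(1+b)\,\mathbf n\otimes\mathbf n .\tag{11}$$
The matrix $G_j$ acts on $X_j$ and has $\lambda_{\max}=1$ and $\lambda_{\min}\ge-1+t^{1/4}/8$.

Let $j\ge1$, and apply (11) also at level $j-1$. There $t_{j-1}\asymp1/L$ and $|\mathbf n|^2\le9/10$, by (9). So all the terms preceding $\psi_j$ have total Hessian
$$\varepsilon^jL^{2j}[a\,G_{j-1}+o(1)],\qquad a\asymp1,\quad\lambda_{\min}(G_{j-1})\ge-\tfrac45,$$
where $o(1)\to0$ as $L\to\infty$, uniformly in $j$.

If $t\ge t_*$, the new Hessian has relative size at most $C_{t_*}\varepsilon$, and (10) follows.

If $t<t_*$, put $\kappa=\varepsilon W'/t\ge\varepsilon/t^2$. Since $X_{j-1}\perp X_j$,
$$(\lambda_{\max}+\lambda_{\min})(aG_{j-1}+\kappa G_j)\ge\tfrac18t^{1/4}\max(a,\kappa)\ge c\,\varepsilon^{1/8}.$$
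The middle expression absorbs the error $O(\kappa t^{1/2})$, and the last absorbs $o(1)$. For $j=0$ the preceding Hessian is the identity, which just adds $2$. This proves (10).

**The gradient.** In directions orthogonal to $X_j$, only $\zeta_j$ varies in $t_j$. In those directions
$$|\partial\psi_j|\le C\varepsilon^{j+1}L^{1/2}|\partial\zeta_j|.$$
Along $p_*$ we have $|\partial\zeta_j|\le C2^j$. Hence $|\nabla\varphi|\ge|p_*|/2$.

If $j\ge L-1$, consider the component of $\nabla\varphi$ in $X_i$, where $i=j-L+1$. By (9), $\psi_i$ contributes a vector of length $\asymp(\varepsilon L)^{i+1}$. Earlier terms contribute $o((\varepsilon L)^{i+1})$, and $\psi_{i+1},\dots,\psi_{j-1}$ contribute nothing. Along $X_i$ we have $|\partial\zeta_j|\le C2^{j-i}L^{i+1}$, so $\psi_j$ contributes at most
$$CL^{1/2}(2\varepsilon)^{L-1}(\varepsilon L)^{i+1}=o((\varepsilon L)^{i+1}).$$
Therefore $|\nabla\varphi|$ is comparable to $(\varepsilon L)^j$, with constants depending only on $d$ and $p_*$.

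**Verification of (3) and (4).** Take a plane containing $\nu$ and a top eigenvector of $H$. The trace of $H$ on this plane is at least $\lambda_{\max}+\lambda_{\min}\ge c_d|H|$. In the original variables we obtain
$$\mathfrak B\ge c_d|p|^2|H|-|q||H|-\tfrac12|p||\nabla q|,\qquad|p|\ge|p_0|/2,\qquad|H|\ge c_dT.$$
The first term dominates if $|p_0|$ and $T$ were chosen large.

Let $r(x)$ be a small fixed multiple of $L^{-j}$. The function $\min(t_{j+1},1)$ is $CL^{j+1}$-Lipschitz and is at most $4/L$ on $\Omega_{j+2}$. So $B(x,r(x))$ misses $\Omega_{j+2}$. Outside $\Omega_0$, take $r$ constant. This gives (3) and (4) with $G=\varepsilon L$.

**The gradient integral.** For a uniform point in a period cube, as $L\to\infty$, the variable $L\mathsf s$ converges in law to a nondegenerate Gaussian, and $\mathsf v\to\frac12$ in probability. Hence $\{D_i\le-\frac12\}$ fills at least an absolute proportion $c_0>0$ of each level-$i$ period cube in $X_i$.

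The next level that uses $X_i$ is $i+L$. Its period cubes subdivide those of level $i$ and have diameter at most $9L^{-i-L}$. Any one that meets $\{D_i\le-\frac12\}$ therefore lies in $\{D_i\le0\}$.

Different blocks are independent, and the product of the first $L$ centred period cubes lies in $\{|x|^2\le21\}$. Thus
$$\big|\{D_i\le0\text{ for }-1\le i\le m\}\big|\ge c_d\,c_0^m.$$
This set lies in $\Omega_m$, so (2) holds with $\Gamma=c_0\varepsilon L$. By (5),
$$\beta=\frac{\log(1/\varepsilon)}{\log L},\qquad\gamma=1-\frac{\log(1/(c_0\varepsilon))}{\log L}.$$
Since $\log L\asymp\log d$, Proposition 4 is proved. ∎

## 4. Approximate eigenfunctions

Fix $\eta>0$, and let $k,R\to\infty$ subject to $R^\beta\le k^{1-7\eta}$. Put $\ell=k^{-\eta}$ in Case I and $\ell=1$ in Case II. With $C$ large and $c$ small, set
$$K=CkR^{1-\beta},\qquad\Lambda=c\,\ell^4kR^{-\beta},\qquad J=\lfloor\Lambda k^{-\eta}\rfloor,\qquad\sigma=1+\eta/3.$$
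Then $k\le K\le k^C$, $J\ge k^\eta$ and $J^\sigma\le\Lambda$. All cutoffs below are rescalings of fixed $G^{1+}$ functions. For $j\le k$, the $j$-th derivatives of $A$ and $V/k^2$ are bounded by $C^{j+1}j!\,\ell^{-j}$.

### 4.1. The state in the well

Near $y=0$ the coefficients are analytic functions of $y$, with
$$\rho=1-\kappa_0|y|^2+O(|y|^3),\qquad A=b_0\mathcal Jy+O(|y|^2).$$
Put $a_0=\sqrt{b_0^2+\kappa_0}$. We seek $\lambda=k^2(1+\mu)$ and a solution $e^{kS(y)}$, multiplied by $e^{ikx_d}$ in Case I. Write $S=-a_0|y|^2/2+F$, where $F$ is a polynomial of degree at most $D$ with $F(0)=0$.

Let $Z=-a_0y-iA$, with linear part $Z_1$. Products of complex vectors are bilinear. The equation is
$$2Z_1\cdot\nabla F+\mu=-\mathcal E-2(Z-Z_1)\cdot\nabla F-(\nabla F)^2-k^{-1}\Delta F-\mu(\rho-1),\tag{12}$$
where $\mathcal E=O(|y|^3)+O(1/k)$ is analytic. We solve it modulo terms of degree greater than $D$.

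The operator $Z_1\cdot\nabla$ is diagonal on monomials in the complex coordinates and their conjugates (in Case I, on the $y^j$). On bidegree $(j',j'')$ its eigenvalue is $-(a_0-b_0)j'-(a_0+b_0)j''$.

Let $\|\cdot\|$ be the $\ell^1$ norm of the coefficients, with weight $\tau^j$ in degree $j$. Let $\|\cdot\|'$ have weight $j\tau^j$. Then
$$\|2Z_1\cdot\nabla F\|\ge c\|F\|',\qquad\|\nabla F\|\le C\|F\|'/\tau,\qquad\|\Delta F\|\le CD\|F\|'/\tau^2.$$
For a small fixed $\tau$ and $D=\lfloor c\tau^2k\rfloor$, (12) is therefore a contraction problem on the ball $\|F\|'+|\mu|\le C\tau^3$. Its part of degree at most two shows that $\mu$ and the $2$-jet of $F$ are $O(1/k)$. The discarded terms are $O(2^{-D})$ for $|y|\le\tau/2$.

Thus $|e^{kS}|\asymp e^{k\phi}$, where $\phi=-a_0|y|^2/2+O(|y|^3)$ has uniformly bounded $C^3$ norm. Since $\delta_0\le a_0/4$, we can fix small numbers $y_1$, $t_0$ and $y_0<y_1/2$ such that
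$$\phi\le\varphi_0-2t_0\ \text{ for }y_1/2\le|y|\le y_1,\qquad\phi>\varphi_0-t_0\ \text{ for }|y|\le y_0.$$
We take $\{|y|\le y_1\}$ disjoint from $\overline{\mathcal O}$. On the cube, and periodically, define
$$\Phi=\begin{cases}k\max(\varphi-t_0,\phi),&|y|\le y_1,\\ k(\varphi-t_0),&|y|\ge y_1.\end{cases}$$
This function is $K$-Lipschitz. Just outside the cube, $\Phi\ge k(\varphi_0-t_0)$. So at every point with $y\ne0$, $\Phi$ is touched from below by a smooth function with nonzero gradient. It follows that $\Phi\le0$, and that in Case II
$$\text{every nonempty set }\{\Phi\ge t\}\text{ is connected and contains }0.\tag{13}$$

Let $u_0$ be our solution, cut off in $y_1/2\le|y|\le y_1$. Then $|Pu_0|\le e^{-ck}e^\Phi$. The imaginary part of $\int\bar u_0Pu_0$ shows that $\operatorname{Im}\lambda=O(e^{-c'k})$, so we may replace $\lambda$ by its real part. This fixes $\lambda=k^2+O(k)$. Using Cauchy's estimates for the derivatives, we get
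$$|Pu_0|\le e^{-2\Lambda}e^\Phi,\qquad|\partial^ju_0|\le C(CK)^je^\Phi\quad(j\le2J).\tag{14}$$

### 4.2. Packets

**Lemma 6.** For each $x_0$ in the cube with $|y|\ge y_0$, there is a function $u_{x_0}=\chi e^{\Theta}$ satisfying (14), where $\chi\ge0$ is a cutoff supported in $B(x_0,c_1\ell^2r(x_0))$. It satisfies $|u_{x_0}|\ge ce^{k(\varphi-t_0)}$ on $B(x_0,1/K)$. On $B(x_0,2c_1\ell^2r(x_0))$,
$$\nabla\Theta=k\big(p+i\xi+iA(x_0)+O(c_1|p|)\big).\tag{15}$$
Here $p=\nabla\varphi(x_0)$, $\xi$ attains $\mathfrak B[\varphi](x_0)$, and $c_1$ is any sufficiently small fixed constant.

*Proof.* Let $\zeta=p+i\xi$. Then $\zeta^2+q(x_0)=0$ and $|\xi|\asymp|p|$. Put
$$H'=H-\frac{\mathfrak B[\varphi](x_0)}{|p|^2+|\xi|^2}\,\mathrm{Id},\qquad w_l=i\sum_j\partial_lA_j\,\zeta_j-\tfrac12\partial_lq .$$
We want a real symmetric $N$ with $(H'+iN)\zeta=w$. This prescribes $N\xi=H'p-\operatorname{Re}w$ and $Np=\operatorname{Im}w-H'\xi$. The only compatibility condition is $p\cdot N\xi=\xi\cdot Np$. It says that the bracket expression for $H'$ vanishes at $\xi$, which is true by construction. We can take $|N|\le C|p|/r$.

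Rotate so that $p=|p|e_1$. Write $x=x_0+\ell rz$, $h=(k|p|\ell r)^{-1}$ and $\Theta=k(\varphi(x_0)-t_0)+\Psi(z)/h$. Let $\Psi_2$ be the quadratic polynomial vanishing at $0$ for which $\Theta/k$ has gradient $\zeta+iA(x_0)$ and Hessian $H'+iN$ at $x_0$.

Put $\Psi=\Psi_2+IF$, where $I$ is integration in $z_1$ from $0$, and put $Z=\nabla\Psi_2-iA/|p|$. The equation $Pe^\Theta=0$ becomes
$$2Z\cdot\nabla IF+(\nabla IF)^2+h\Delta IF+\mathcal E=0,\qquad\mathcal E=Z^2+h\operatorname{div}Z+\frac V{k^2|p|^2}.\tag{16}$$
The first component of $Z(0)$ is $1$. By the choice of $\zeta$ and $N$, the $1$-jet of $\mathcal E$ is $O(h)$.

We solve (16) modulo degrees greater than $D=\lfloor c\ell kR^{-\beta}\rfloor$. With $\mathbf t=(\epsilon\tau,\tau,\dots,\tau)$, use the algebra norm
$$\|F\|=\sum_j\frac1{j!}\max_{|\mathbf j|=j}|\partial^{\mathbf j}F(0)|\,\mathbf t^{\mathbf j}.$$
It dominates the supremum on the complex region $\sum|z_i|/\mathbf t_i\le1$. On polynomials of degree at most $D$,
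$$\partial_1I=\mathrm{Id},\qquad\|\partial_iI\|\le\epsilon\ \ (i>1),\qquad\|h\Delta I\|\le ChD/(\epsilon\tau).$$
The degree-$D$ Taylor polynomials of the coefficients satisfy $\|Z-Z(0)\|\le C\tau$ and $\|\mathcal E\|\le C(\tau^2+h)$.

Choose $\epsilon$, $\tau$ and the constant in $D$ small, in that order; by (3), this makes $hD$ as small as needed. The contraction principle gives a solution with $\|F\|\le C(\tau^2+h)$. The part of (16) of degree at most one shows that the $1$-jet of $F$ is $O(h)$. The discarded terms and Taylor remainders are $O(2^{-D})$ on a fixed ball.

Hence $\Psi-\Psi_2=O(h|z|+|z|^3)$, with the corresponding gradient bound, which gives (15). By (4), for $|z|\le c_1\ell$,
$$\operatorname{Re}\Theta\le k(\varphi-t_0)-c\ell|z|^2/h+C.$$
Cutting off at $|z|\asymp c_1\ell$ makes a relative error of at most $k^C\exp(-c\ell^4k|p|r)$. By (3), this and $k^C2^{-D}$ total at most $e^{-2\Lambda}$.

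Finally, $|\nabla\Theta|\le CK$ on a complex ball of radius $c\ell r\gg J/K$. This gives the lower bound. Cauchy's estimate at radius $j/K$ gives $|\partial^je^\Theta|\le(CK)^j|e^\Theta|$. The cutoff satisfies $|\partial^j\chi|\le C(Cj^\sigma/\ell^2r)^j\le C(CK)^j$ for $j\le2J$. ∎

### 4.3. A random sum

For a continuous real $U$ on $M$, and a vector $\mathbf h$ parallel to a coordinate axis, put
$$Y(U,\mathbf h)=\{x:U(x)U(x+\mathbf h)<0\}.$$
On each line parallel to $\mathbf h$, every point of $Y$ lies within $|\mathbf h|$ of a zero of $U$. Integrating over lines gives
$$\mathcal N(U)\ge c\,|Y(U,\mathbf h)|/|\mathbf h|,\tag{17}$$
uniformly for metrics near the flat one. Also, $|Y(U,\mathbf h)|$ is lower semicontinuous in $U\in L^2$.

In Case II, fix a cubical grid of mesh $\asymp e^{-\log^2k}$ with a vertex at $0$.

**Lemma 7.** There is a function $u$, real in Case I, with the following properties, where $\tilde U=\operatorname{Re}(e^{i\iota kt}u)$.

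- **(a)** $|Pu|\le e^{-\Lambda}e^\Phi$, and $|\partial^ju|\le k^C(CK)^je^\Phi$ for $j\le2J$.
- **(b)** $\int_M(e^\Phi/|\tilde U|)^{1/2}\le k$.
- **(c)** In Case II, $|u(0)|\ge1/k$, and $|u|\ge e^{-\log^3k}e^\Phi$ on all grid edges.
- **(d)** For some $\mathbf h$ with $|\mathbf h|\ge k^{-C}$, $|Y(\tilde U,\mathbf h)|/|\mathbf h|\ge ckR^\gamma/\log R$.

*Proof.* Let $u_1,u_2,\dots$ be the at most $k^C$ packets centred on a $1/K$-net of $\{|y|\ge y_0\}$. Put $u=\sum_{i\ge0}g_iu_i$, with independent standard complex Gaussians $g_i$. In Case I take the real part. The variance of $u(x)$ is at least $ce^{2\Phi(x)}$ everywhere.

With probability $1-o(1)$, all $|g_i|\le k$, which gives (a). The integral in (b) has bounded expectation, so (b) also has probability $1-o(1)$.

For (c), use $\mathbb P(|u(x)|\le\epsilon e^{\Phi(x)})\le C\epsilon^2$. Apply it at $0$. Apply it also, with $\epsilon=2e^{-\log^3k}$, at points spaced $\epsilon k^{-C}$ apart along the edges. There are at most $\epsilon^{-1}e^{C\log^2k}$ such points, and $e^{-\Phi}u$ is $k^C$-Lipschitz by (a). So (c) has probability $1-o(1)$.

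For (d), by (2) and (3) there is a number $\mathfrak a$ such that
$$\Sigma=\{x\in\mathcal O:\mathfrak a\le|\nabla\varphi|\le2\mathfrak a\}\quad\text{has}\quad\mathfrak a|\Sigma|\ge cR^\gamma/\log R.$$
In particular $\mathfrak a\to\infty$. Put $\mathbf h_j=ce_j/(k\mathfrak a)$ for $1\le j\le d$.

Every packet that is nonzero at $x\in\Sigma$ has $|p|\asymp|\xi|\asymp\mathfrak a$. By (15), its phase increments $\theta_{ij}$ from $x$ to $x+\mathbf h_j$ satisfy $c\le\max_j|\theta_{ij}|\le1$. So the vectors $\mathbf u(x)=(u_i(x))_i$ satisfy
$$\sum_j\operatorname{dist}\big(\mathbf u(x),\mathbb R\,\mathbf u(x+\mathbf h_j)\big)^2\ge\sum_{i,j}|u_i(x)|^2\sin^2\theta_{ij}\ge c|\mathbf u(x)|^2.$$
The probability of a sign change is the real angle between the two vectors, divided by $\pi$. Thus the total measure of the sets $Y(\tilde U,\mathbf h_j)$ over $\Sigma$ has expectation at least $c|\Sigma|$. It is always at most $C|\Sigma|$, so it exceeds $c|\Sigma|/2$ with probability bounded below. Hence some sample satisfies (a)–(d). ∎

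## 5. Correction by trigonometric polynomials

In Case II, $\vartheta$ is as in Section 2. In Case I put $r_0=(J/k)^{2/3}$, so that
$$kr_0^2=o(J),\qquad J^\sigma\le kr_0.$$
In that case let $\vartheta(y)$ be a cutoff at scale $r_0$, vanishing near $0$ and equal to $1$ for $|y|\ge r_0$. In both cases $|\partial^j\vartheta|\le C(CK)^j$ for $j\le2J$.

**Proposition 8.** There are real trigonometric polynomials $b,a$ of degree at most $CK$ and supremum norm at most $e^{-\Lambda/3}$, with $a=0$ in Case I, and a function $w$ with $\|e^{-\Phi}w\|_2\le e^{-\Lambda/2}$, such that
$$P_{f+\vartheta b,\;A+\vartheta a}(u+w)=0.$$

*Proof.* In Case I all functions are real. Put
$$\|v\|_{(j)}=\max_{i\le j}K^{-i}\|e^\Phi\partial^iv\|_2,\qquad E=\big(1-(2K)^{-2}\Delta\big)^{-1}.$$
Since $\Phi$ is $K$-Lipschitz, integration by parts gives $\|Ev\|_{(j+2)}\le C\|v\|_{(j)}$. The same holds with $-\Phi$ in place of $\Phi$. Consider
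$$\mathcal F(z,b,a,\tau)=(P_{f+\vartheta b,A+\vartheta a}+i\tau)(u+Ez)\in L^2(e^{-2\Phi}).$$
Here $z\in L^2(e^{-2\Phi})$, and $b,a$ are polynomials of degree at most $C_1K$, with the $L^2$ norm. The variables $a$ and $\tau\in\mathbb R$ are omitted in Case I.

Let $\mathcal L=D\mathcal F(0)$, and take its adjoint with respect to $\operatorname{Re}\int\bar v\,(\cdot)$. We shall prove that
$$\|\mathcal L^*v\|\ge e^{-\Lambda/10}\|v\|_{(0)}.\tag{18}$$

Granting this, $\mathcal L$ has a right inverse of norm at most $e^{\Lambda/10}$. We have $\|\mathcal F(0)\|\le Ce^{-\Lambda}$. By Bernstein's inequality, $\|D^2\mathcal F\|\le k^C$ on a ball of radius $k^{-C}$. The contraction principle then gives a zero of $\mathcal F$ of norm at most $e^{-2\Lambda/3}$. Pairing the equation with $u+Ez\ne0$ shows that $\tau=0$, and the proposition follows.

Suppose (18) fails for some $v$ with $\|v\|_{(0)}=1$. Call a quantity *negligible* if it is $O(e^{-cJ})$. By interpolation, a function that is negligible in $L^2$ and has $C^2$ norm $e^{o(J)}$ is negligible in $C^1$.

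*Step 1: smoothing $v$.* The $z$-component of $\mathcal L^*v$ is $EPv$. Write $P=\Delta+Q$ and put
$$S=E\big(1+(2K)^{-2}Q\big),\qquad\text{so that}\qquad1-S=-(2K)^{-2}EP.$$
The operator $Q$ has first order, and $J^\sigma=o(K)$. Leibniz's rule therefore gives $\|Sv\|_{(j+1)}\le C\|v\|_{(j)}$, uniformly for $j\le2J$. For $j=0$ one writes $Q$ in divergence form.

Since $J=o(\Lambda)$, the differences $v-S^iv=\sum_{l<i}S^l(1-S)v$ are negligible in $\|\cdot\|_{(0)}$ for $i\le J+3$. So is
$$PS^{J+3}v=-(2K)^2E^{-1}S^{J+3}(1-S)v.$$
Replace $v$ by $S^{J+3}v$. Now $\mathcal L^*v$ and $\|Pv\|_{(0)}$ are negligible, and
$$\|v\|_{(0)}\to1,\qquad\|v\|_{(J+3)}\le C^J,\qquad\|v\|_{(j)}\le C_j\ \text{ for each fixed }j.$$
Sobolev's inequality on balls of radius $1/K$ gives $|\partial^jv|\le k^Ce^{-\Phi}$ for $j\le4$.

*Step 2: removing the frequency restriction.* Put
$$T_1=\mathcal D(\operatorname{Re}(\bar uv)/f),\qquad T_2=\operatorname{Im}(\bar v\nabla_Au+\bar u\nabla_Av).$$
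By (1), the Fourier projections of $\vartheta T_1$, and in Case II of $\vartheta T_2$, to degrees at most $C_1K$ are negligible.

The weights $e^{\pm\Phi}$ cancel in these products. Their $J$-th derivatives therefore have $L^2$ norm at most $(C_2K)^J$, with $C_2$ independent of $C_1$. Choose $C_1=3C_2$. Then the Fourier tails are $O(3^{-J})$, so the functions themselves are negligible in $L^2$.

*Step 3, Case II.* We have $\vartheta\ge c|x|^4$ and $|T_i|\le k^C$. Hence $T_1$ and $T_2$ are negligible in $L^2$, and so in $C^1$. Since $\mathcal D\ge1$, the function $\operatorname{Re}\bar uv$ is also negligible in $C^1$.

The vector $X=\bar v\nabla_Au+\bar u\nabla_Av$ equals $\nabla\operatorname{Re}(\bar uv)+iT_2$, so it is negligible too. Now use the identity
$$\bar uu^2\,\nabla(v/u)=uX-2\operatorname{Re}(\bar uv)\nabla_Au.$$
With Lemma 7(c), it gives $|\nabla(v/u)|\le e^{-cJ}e^{-2\Phi}$ on the grid edges.

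By (13), every vertex $x$ is joined to $0$ by a simple edge path on which $\Phi\ge\Phi(x)-1$. The path has length at most $e^{C\log^2k}$. Put $c_*=v(0)/u(0)=O(k^C)$. Integrating along the path shows that $e^\Phi(v-c_*u)$ is negligible at every vertex.

Since $\Phi\le0$, this function is $k^C$-Lipschitz. It is therefore $O(k^{-\infty})$ everywhere, and
$$\int\bar uv=c_*\int|u|^2+O(k^{-\infty}).$$
The real part of the left side is negligible. So is its imaginary part, which is the $\tau$-component of $\mathcal L^*v$. As $\int|u|^2\ge k^{-C}$, we get $c_*=O(k^{-\infty})$. Thus $\|v\|_{(0)}\to0$, a contradiction.

*Step 3, Case I.* On $|y|\ge r_0$ the function $\mathcal D(uv/f)$ is uniformly negligible, and $|uv|\le k^C$. Apply the maximum principle with the barrier
$$k^C\,\frac{\cosh(ck(\pi-|y|))}{\cosh(ck(\pi-r_0))}.$$
Since $kr_0\ge J$, it shows that $uv$ is negligible on $|y|\ge2r_0$. On that set Lemma 7(b) gives
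$$\int|e^\Phi v|^2\le k^C\sup|uv|^{1/2}\int(e^\Phi/|u|)^{1/2},$$
which is negligible.

On $|y|\le5r_0$ we have $|\Phi|\le Ckr_0^2=o(J)$. So $v$ is negligible in $C^1$ on $3r_0\le|y|\le4r_0$. Let $\chi(y)$ equal $1$ for $|y|\le3r_0$ and vanish for $|y|\ge4r_0$. Then $P(\chi v)$ is negligible in $L^2$.

In this slab $f=f_0$, so $V=V(y)$ and $|V'|\le Ck^2|y|$. For $\varsigma=C'k$ with $C'$ large, split $e^{\varsigma y^2/2}Pe^{-\varsigma y^2/2}$ into its symmetric part $\Delta+\varsigma^2y^2+V$ and its antisymmetric part $-\varsigma(2y\partial_y+1)$. Their commutator is
$$-4\varsigma\partial_y^2+4\varsigma^3y^2+2\varsigma yV'\ \ge\ \varsigma(-4\partial_y^2+\varsigma^2y^2)\ \ge\ 2\varsigma^2 .$$
Hence $\|\chi v\|_2\le e^{Ckr_0^2}\|P(\chi v)\|_2$, which is negligible. Again $\|v\|_{(0)}\to0$, a contradiction. This proves (18). ∎

By Lemma 7(b) and Chebyshev's inequality, $|w|<e^{-\Lambda/4}e^\Phi<|\tilde U|$ outside a set of measure $O(ke^{-\Lambda/8})$. So the exact eigenfunction $U$ obtained from $u+w$ still satisfies
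$$|Y(U,\mathbf h)|/|\mathbf h|\ge ckR^\gamma/\log R.\tag{19}$$

## 6. Passing to one fixed metric

**Lemma 9.** Let $(f,A)\in\mathcal U$, suppose $\mathcal D>0$, and let $Pu=0$ with $u\neq0$. Keep $k$ fixed. There are arbitrarily small multiples of an element of $\mathcal V$ such that the perturbed problem has a *simple* eigenvalue near $\lambda$, with eigenvector near $u$ in $L^2$.

*Proof.* Let $\mathcal K=\ker P$, and let $\mathcal K'$ be the orthogonal complement of $u$ in $\mathcal K$, with respect to $\rho\,dx$. For $\mathbf c\in\mathcal V$, let $Q_{\mathbf c}$ be the Hermitian form of $P'(\mathbf c)$ on $\mathcal K$. In Case I everything is real.

By analytic perturbation theory [Ka], the first-order splitting of $\lambda$ in the direction $\mathbf c$ is given by the eigenvalues and eigenvectors of $-Q_{\mathbf c}$. It therefore suffices to find $\mathbf c$ with $Q_{\mathbf c}(u,\cdot)=0$ and $Q_{\mathbf c}$ positive definite on $\mathcal K'$.

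Suppose there is none. Separating a subspace from the cone of positive definite forms gives vectors $v_i\in\mathcal K'$, not all zero, and $v'\in\mathcal K$, such that
$$\sum_iQ_{\mathbf c}(v_i,v_i)=\operatorname{Re}Q_{\mathbf c}(u,v')\qquad\text{for all }\mathbf c\in\mathcal V.$$
The allowed perturbations are dense in $L^2$, and $\mathcal D$ is injective. On a ball where $u\ne0$, put $h_i=v_i/u$ and $h'=v'/u$. Then (1) gives
$$\sum|h_i|^2=\operatorname{Re}h',\qquad2\sum\operatorname{Im}(\bar h_i\nabla h_i)=\operatorname{Im}\nabla h',$$
the second identity being trivial in Case I. Hence $\nabla h'=2\sum\bar h_i\nabla h_i$.

Each of $h_i,h'$ solves $\Delta h+2u^{-1}\nabla_Au\cdot\nabla h=0$. Substituting the formula for $\nabla h'$ gives $\sum|\nabla h_i|^2=0$. By unique continuation [Ar], every $v_i$ is a multiple of $u$, and hence zero. This is a contradiction. ∎

**The iteration.** Measure perturbations in the Banach norm
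$$\|h\|_{\mathcal M}=\sup_j\frac{\|\partial^jh\|_\infty}{j!\,\mathcal M_j}.$$
It is finite on $\mathcal V$. Below we choose $R=R(k)$, independently of $(f,A)\in\mathcal U$, so that the correction of Proposition 8 tends to zero in this norm.

Given such a choice, start from any pair in $\mathcal U$. Apply Proposition 8 with $k$ very large, and then Lemma 9. This gives an arbitrarily close pair in $\mathcal U$ with a simple eigenvalue satisfying (19).

A simple eigenpair depends continuously on the coefficients, and $|Y|$ is lower semicontinuous. So (19), with a smaller $c$, and $\lambda\sim k^2$ persist on a closed $\|\cdot\|_{\mathcal M}$-ball about the new pair.

Repeat inside that ball, with radii tending to zero. The nested balls have a common point. It defines a $C^{\mathcal M}$ metric, since this class is closed under composition with analytic functions. The constant $c$ changes with the stage, but $k$ is chosen after it. By (17), for any prescribed $\gamma'<\gamma$ the limit metric has eigenfunctions with
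$$\lambda_j\sim k_j^2\to\infty,\qquad\mathcal N(U_j)\ge k_jR(k_j)^{\gamma'}.\tag{20}$$

Let $\beta_n$ be the number $\beta$ for $d=n$. Let $\gamma_n$ be the smallest of the numbers $\gamma$ for $d\in\{n-2,n-1,n\}$ with $d\ge3$.

**Proof of Theorem 1.** Use Case I, with $\mathcal M_j=j!^{s-1}$. Choose $x>0$ with
$$x<(s-1)(1-\beta x),\qquad1+\gamma x>2\alpha.$$
The hypothesis on $\alpha$ permits this. Put $R=k^x$ and take $\eta$ small. Then
$$\Lambda\asymp k^{1-\beta x-4\eta},\qquad K\asymp k^{1-\beta x+x},\qquad1/r_0\asymp k^{\frac23(\beta x+5\eta)}\le k^x.$$
Bernstein's inequality and Leibniz's rule give
$$\|\vartheta b\|_{\mathcal M}\le C\exp\Big(-\frac\Lambda3+CK^{1/s}+Cr_0^{-1/(s-\sigma)}\Big).$$
For small $\eta$, the first inequality on $x$ makes both positive terms $o(\Lambda)$. So the correction tends to zero, and (20) proves the theorem. ∎

**Proof of Theorem 2.** For odd $n$, use Case II. For even $n$, take the product of the $(n-1)$-dimensional example with a circle. Fix $\eta=1/10$.

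The corrections are trigonometric polynomials, and $K\le C\Lambda R$. Their norm is at most
$$Ce^{-\Lambda/3}\sup_j\frac{(CK)^j}{j!\,\mathcal M_j}.$$
For $j\le\Lambda/\log^2k$, the ratio is $e^{o(\Lambda)}$. For larger $j$, it is at most $\exp(CK/\omega(j))$. So the corrections tend to zero provided
$$R=o\big(\omega(\Lambda/\log^2k)\big).\tag{21}$$
The choice $R=\min(\omega(\sqrt k)^{1/2},k^{1/4})$ tends to infinity and satisfies (21), since $\Lambda\ge ck^{3/4}$. This proves the first assertion.

Now let $\omega(t)=t^{o(1)}$, and fix a small $\epsilon>0$. There are infinitely many $k$ with $\omega(k^{1-\epsilon})\ge\omega(2k)^{1-2\epsilon}$. Otherwise we would have
$$\log\omega(t)\ge(1-2\epsilon)^{-1}\log\omega(t^{1-3\epsilon/2})$$
for all large $t$, and iterating this would make $\log\omega(t)/\log t$ unbounded.

Along these $k$, take $R=\omega(2k)^{1-3\epsilon}$. Then $\Lambda=k^{1-o(1)}$, so (21) holds. For $\epsilon$ small enough, (20) gives the second assertion. ∎
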